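\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn-thm}[thm]{Definition-Theorem}
\newtheorem{dfn-pro}[thm]{Definition-Proposition}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cau}[thm]{Caution}
\theoremstyle{remark}
\newtheorem{rmks}[thm]{Remarks}
\newtheorem{exs}[thm]{Examples}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\fra}[1]{\mathfrak{#1}}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\scr}[1]{\mathscr{#1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\KK}{\mathbb{KK}}
\newcommand{\RKK}{\mathbb{RKK}}
\newcommand{\Fam}{{\rm Fam}}
\newcommand{\Ind}{{\rm Ind}}
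\newcommand{\Map}{{\rm Map}}
\newcommand{\vac}{{\rm vac}}
\newcommand{\osc}{{\rm osc}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\re}{{\rm Re}}

\begin{document}
\title{An infinite-dimensional index theorem for gauge groups in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\G$ be the gauge group of a principal bundle with compact structure group over a closed manifold of any dimension, and let $\A$ be the space of connections. We prove that $\G$-equivariant $KK$-theory coincides, for all coefficient algebras, with the theory of equivariant families of Kasparov modules over $\A$. For a locally compact group, the corresponding statement is the strong Baum-Connes property. In particular, the Fredholm representations of $\G$ are classified up to homotopy by the $K$-theory of the moduli stack of connections. This is a Freed-Hopkins-Teleman type theorem in every dimension. The isomorphism is an index map, defined by a Dirac operator on $\A$ which is built from anharmonic oscillators on spaces of jets.
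\end{abstract}

\tableofcontents

\section{Introduction}

The Atiyah-Singer theorem \cite{ASi1} relates a $K$-theory class on a closed manifold to an analytic object, the index. Kasparov \cite{Kas88} extended this relation to proper actions of locally compact groups, where it underlies the Baum-Connes conjecture. Takata \cite{T1} proposed a further extension, to infinite-dimensional groups acting on infinite-dimensional manifolds. He introduced equivariant $KK$-theory for the loop group $LT$ of the circle, and proved an index theorem for three particular Kasparov modules over the Higson-Kasparov-Trout algebra \cite{HKT}. For a general loop group $LG$, he predicted that the space of connections on the circle plays the role of the universal proper space, and that the Freed-Hopkins-Teleman isomorphism \cite{FHT2} inverts a map of Baum-Connes type.

A loop group is the gauge group of a bundle over the circle. We allow a base of any dimension. Let $M$ be a closed, connected, oriented manifold of dimension $d\geq1$, let $G$ be a compact connected Lie group, and let $P\to M$ be a principal $G$-bundle. We write $\G$ for its gauge group, $\G_*$ for the subgroup acting trivially on one fiber, and $\A$ for the space of connections.

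\begin{prob}\label{problem}
Construct an index map from equivariant $K$-theory classes on $\A$ to $\G$-equivariant Kasparov modules. Decide whether it accounts for the whole of $\G$-equivariant $KK$-theory.
\end{prob}

The locally compact theory shows what the best possible answer would be. Let $\Gamma$ be a second countable locally compact group with universal proper space $\underline{E}\Gamma$. A Kasparov module can be viewed as a constant family, which gives a map $KK_\Gamma(A,B)\to RKK_\Gamma(\underline{E}\Gamma;A,B)$. The source is analytic, and the target is accessible to algebraic topology.

\begin{fact}[\cite{HK,MN}]\label{fact HK}
$(1)$ If this map is bijective for all $A$ and $B$, then $\Gamma$ satisfies the Baum-Connes conjecture with coefficients. The hypothesis is known as ``$\gamma=1$'', or as the strong Baum-Connes property.

$(2)$ The hypothesis holds if $\Gamma$ has a metrically proper action on a Hilbert space by affine isometries.
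\end{fact}

Our main result is that every gauge group has this property. Following Takata's later paper \cite{T2}, the equivariant groups $\KK_\G$ are defined as inductive limits over the Sobolev completions of $\G$. The groups $\RKK_\G(\A;A,B)$ consist of equivariant families over $\A$. Both are defined in Section \ref{sec KK}.

\begin{thm}[Theorem \ref{main}]\label{intro main}
Let $A$ and $B$ be separable graded $C^*$-algebras with continuous actions of some Sobolev completion of $\G$. Then the constant family map
$$\Fam:\KK_\G(A,B)\longrightarrow \RKK_\G(\A;A,B)$$
is an isomorphism. Its inverse $\Ind$ is given by coupling a family to a Dirac operator on $\A$. The same holds for every subgroup of $\G$.
\end{thm}

A cycle for $\KK_\G(\bb{C},\bb{C})$ is a \emph{Fredholm representation}: a pair of unitary representations together with a Fredholm operator intertwining them modulo compact operators. Theorem \ref{intro main} classifies these up to homotopy, with no condition on the energy.

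\begin{thm}[Theorem \ref{computations}]
$(1)$ There are isomorphisms
$$\KK_\G(\bb{C},\bb{C})\cong K^0_\G(\A),\qquad \KK_{\G_*}(\bb{C},\bb{C})\cong K^0\bigl(\Map_*(M,BG)_P\bigr).$$
The right hand sides are representable $K$-groups, and the left hand sides need no completion.

$(2)$ If the non-equivariant groups $KK_*(A,B)$ vanish, then $\KK_{\G_*}(A,B)=0$.

$(3)$ For $M=S^1$, every group $\KK_{LG}(A,B)$ is an ordinary $G$-equivariant Kasparov group of two bundles of $C^*$-algebras over $G$.
\end{thm}

On the circle, $\Fam$ sends the cubic Dirac operator of a positive energy representation to its Freed-Hopkins-Teleman family. On a Riemann surface, $K^0_\G(\A)$ is the $K$-theory of the moduli stack of holomorphic bundles \cite{AB,TW}.

Let us describe the two difficulties. The first appears when $d\geq2$. The method of Fact \ref{fact HK} (2), and with it the Higson-Kasparov-Trout algebra, needs an action which is both isometric and proper. The gauge action is isometric for the $L^2$-metric on $\A$. However, by concentrating a gauge transformation in smaller and smaller balls, one obtains a sequence with bounded $L^2$-displacement and no uniformly convergent subsequence. Higher Sobolev metrics exclude such sequences, but they are not invariant unless $G$ is abelian. The second difficulty is the absence of a Haar measure. For a general algebra $A$, it is not even clear that a non-zero covariant representation exists.

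We proceed as follows. We record the jets of a gauge transformation at finitely many points of $M$, which gives genuine affine actions of $\G$ on finite-dimensional spaces. We measure jets in $L^p$ for a large $p$. Accordingly, at each point we replace the harmonic oscillator by a supersymmetric oscillator with potential $|w|^p$. After a rescaling, the total operator is almost invariant, with an error \emph{independent of the number of points}. An equivariant smoothing map, defined by reproducing kernels, sends $L^p$-bounded sets of jets to relatively compact sets of connections. Finally, we transport the operator to the $L^2$-space of a quasi-invariant measure on $\A$. The result is almost invariant and almost local on $\A$, and it is homotopic to the trivial representation. These three properties imply the theorem.

We turn to earlier work. Takata's program continues in \cite{T2}, with Poincar\'e duality and topological assembly maps for $LT$, and in \cite{T3,T4}, which treat loop spaces and Hilbert manifolds. Loizides \cite{Loi} inverted the Freed-Hopkins-Teleman map by means of the assembly map of a locally compact subgroup. We know of no previous computation of the Kasparov groups of a non-abelian gauge group in dimension $d\geq2$.

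Several of our tools come from elsewhere. The infinite tensor product of oscillators, and the homotopy which shrinks an affine action to an orthogonal one, are due to Higson and Kasparov \cite{HK}; see also \cite{GWY}. Our anharmonic vector field is the Mazur map. Kasparov and Yu \cite{KY} used that map to construct Bott elements, and Wang, Xie, Yu and Zhu \cite{WXYZ} used it in a Bott-Dirac operator to prove the coarse Baum-Connes conjecture for subspaces of $\ell^p$. The use of triangular actions on jets goes back to Connes \cite{Con}. Like Nishikawa's direct splitting method \cite{Nis}, our argument uses one almost local cycle and no proper algebra. Section \ref{sec asymptotic} adapts the asymptotic picture of \cite{CH,DWW}. The measure of Section \ref{sec L2} is the counterpart of Shavgulidze's measures on diffeomorphism groups \cite{Sha}; it is only a tool here, and we include a construction for completeness.

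The paper is organized as follows. Section \ref{sec finite} contains the finite-dimensional estimates. In Section \ref{sec KK} we define the equivariant groups and reformulate their cycles. Section \ref{sec connections} constructs finite-dimensional models of $\A$ and an $L^2$-space of $\A$. Section \ref{sec main} is the main part, where we define the Dirac operator and prove the index theorem. Section \ref{sec comp} gives the computations.

\begin{rmks}
$(1)$ Algebras, modules, tensor products and commutators are $\bb{Z}_2$-graded. $\scr{S}$ is $C_0(\bb{R})$, graded by even and odd functions. We put $\re(T)=(T+T^*)/2$.

$(2)$ $\ca{L}(E)$ and $\ca{K}(E)$ are the adjointable and the compact operators on a Hilbert module $E$. A {\bf family} is a bounded $*$-strongly continuous map from a metrizable space to $\ca{L}(E)$. A {\bf compact family} is a bounded norm-continuous map to $\ca{K}(E)$. Compact families form an ideal in the algebra of families.

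$(3)$ Since parameter spaces are metrizable, continuity can be tested on compact subsets. We often use that a continuous map is uniformly continuous \emph{near} a compact set: only one of the two points being compared has to lie in that set.

$(4)$ The constant $C$ may change from line to line. The parameter of a homotopy is $\varsigma$.
\end{rmks}

\section{The finite-dimensional case}\label{sec finite}

In this section we fix an integer $\kappa\geq1$ and put $p=4\kappa+2$. We also fix a finite-dimensional Hermitian space $\mathsf{V}=\mathsf{V}_0\oplus\cdots\oplus\mathsf{V}_m$. Let $\fra{n}$ be the space of endomorphisms of $\mathsf{V}$ which strictly raise the degree. We regard it as a real Euclidean space with the Hilbert-Schmidt norm.

\subsection{An anharmonic Bott-Dirac operator}

For $w\in\fra{n}$, put $\Phi(w)=|w|^{2\kappa+2}/(2\kappa+2)$ and $\beta(w)=\nabla\Phi(w)=|w|^{2\kappa}w$. Then $|\beta(w)|^2=|w|^p$. On the graded Hilbert space $H_0=L^2(\fra{n},\bigwedge^*\fra{n}\otimes\bb{C})$, consider the odd operator
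$$\ca{B}=d+d^*+\beta\wedge+\beta\lrcorner.$$

\begin{lem}\label{oscillator}
$\ca{B}$ is essentially self-adjoint on $C_c^\infty$, has compact resolvent, and commutes with $O(\fra{n})$. Its kernel is spanned by a unit vector $\vac$ proportional to $e^{-\Phi}$. Moreover,
\begin{equation}\label{graph}
\|\nabla\psi\|^2+\bigl\||w|^{p/2}\psi\bigr\|^2\leq2\|\ca{B}\psi\|^2+C\|\psi\|^2.
\end{equation}
\end{lem}

\begin{proof}
Essential self-adjointness follows from finite propagation speed \cite{Che}. We have $\ca{B}^2=\nabla^*\nabla+|w|^p+h(w)$ with $|h(w)|\leq C|w|^{2\kappa}$. This gives (\ref{graph}), and hence the compactness of the resolvent. In an orthonormal basis $e_i$,
$$\ca{B}^2=\sum_i(\partial_i+\partial_i\Phi)^*(\partial_i+\partial_i\Phi)+2\sum_{i,j}(\partial_i\partial_j\Phi)\,(e_i\wedge)(e_j\lrcorner).$$
The Hessian of $\Phi$ is positive definite away from $0$. So an element of the kernel has degree zero and is killed by every $\partial_i+\partial_i\Phi$.
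\end{proof}

\subsection{Triangular actions}

Let $\mathsf{T}$ be the group of endomorphisms $T=\sigma(T)+n$ of $\mathsf{V}$, where $\sigma(T)$ is a degree-preserving unitary and $n\in\fra{n}$. For a block triangular endomorphism $T$ and $s\geq0$, let $T^{[s]}$ be obtained by multiplying the part which raises the degree by $i$ by $s^i$. The map $T\mapsto T^{[s]}$ is multiplicative, and $T^{[0]}=\sigma(T)$.

\begin{dfn}
For $z\geq0$ and $0\leq s\leq1$, we define an affine action of $\mathsf{T}$ on $\fra{n}$ by
$$\alpha_{z,s}(T)w=\sigma(T)\,(z+w)\,(T^{[s]})^{-1}-z,$$
and we write $T*w=\alpha_{1,1}(T)w$. Its linear part is the product of an orthogonal map and a unipotent map, so it preserves the Lebesgue measure. We obtain a unitary representation on $H_0$,
$$(U_{z,s}(T)\psi)(w)=\bigl(\textstyle\bigwedge^*{\rm Ad}_{\sigma(T)}\bigr)\,\psi\bigl(\alpha_{z,s}(T)^{-1}w\bigr).$$
\end{dfn}

This is strongly continuous in $(z,s,T)$. For $s=0$ it commutes with $\ca{B}$ and fixes $\vac$. For $\eta,s>0$ we have the scaling relations
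\begin{equation}\label{scaling}
\eta\,\alpha_{z,s}(T)w=\alpha_{\eta z,s}(T)(\eta w),\qquad (\alpha_{1,s}(T)w)^{[1/s]}=T*w^{[1/s]}.
\end{equation}

\begin{lem}\label{one site}
Let $K\subseteq\mathsf{T}$ be compact. For $T\in K$, $U=U_{z,s}(T)$ and $\psi\in C_c^\infty$,
$$\|(U\ca{B}U^{-1}-\ca{B})\psi\|^2\leq C_K\,s^2\bigl(\|\ca{B}\psi\|^2+(1+z^p)\|\psi\|^2\bigr).$$
\end{lem}

\begin{proof}
Put $1+n=T^{[s]}\sigma(T)^{-1}$, so that $n\in\fra{n}$ and $|n|\leq C_Ks$. Then $U=SU_{z,0}(T)$, where $(S\psi)(w)=\psi(w')$ and $w'=w+(z+w)n$. Hence $U\ca{B}U^{-1}=S\ca{B}S^{-1}$. The difference $S(d+d^*)S^{-1}-(d+d^*)$ is a first order operator with constant coefficients of size at most $C_Ks$. The potential changes by at most
$$|\beta(w')-\beta(w)|\leq C|w'-w|(|w|+|w'|)^{2\kappa}\leq C_K\,s\,(z+|w|)^{p/2}.$$
Now apply (\ref{graph}).
\end{proof}

\subsection{Estimates independent of the dimension}

Let $\Lambda$ be a finite set. Take numbers $\vartheta_x\in(0,1]$ and $q_x\geq0$ for $x\in\Lambda$, and a number $\eta>0$, such that
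$$\sum_xq_x\leq1,\qquad \eta^p|\Lambda|\leq1.$$
On the graded tensor product $\bigotimes_{x\in\Lambda}H_0$, consider the self-adjoint operator
$$D=\eta^{p/2}\sum_x\vartheta_x^{-1}\ca{B}_x.$$
We use the rescaled coordinates $u_x=\eta w_x$, and put $\|u\|_p^p=\sum_x|u_x|^p$ and $z_x=q_x^{1/p}/\eta$.

\begin{pro}\label{many sites}
The constants below do not depend on $\Lambda$, $\vartheta_x$, $q_x$ or $\eta$.

$(1)$ If $T_x\in K$ for all $x$, $s\in[0,1]$ and $U=\bigotimes_xU_{z_x,s\vartheta_x}(T_x)$, then
$$\|U(D\pm i)^{-1}U^{-1}-(D\pm i)^{-1}\|\leq C_K\,s.$$

$(2)$ For $R>0$, we have $\|1_{\{\|u\|_p>R\}}(D\pm i)^{-1}\|\leq CR^{-p/2}$.
\end{pro}

\begin{proof}
We compute on the algebraic tensor product of the spaces $C_c^\infty$. It is a core for $D$, and $U$ preserves it. Odd symmetric operators $Z_x$ acting on different factors anticommute, so $\|\sum Z_x\psi\|^2=\sum\|Z_x\psi\|^2$. In particular $\eta^p\sum\|\ca{B}_x\psi\|^2\leq\|D\psi\|^2$. By the same identity and Lemma \ref{one site},
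\begin{align*}
\|(UDU^{-1}-D)\psi\|^2&\leq C_K\,\eta^p\sum_x\vartheta_x^{-2}(s\vartheta_x)^2\bigl(\|\ca{B}_x\psi\|^2+(1+z_x^p)\|\psi\|^2\bigr)\\
&\leq C_K\,s^2\Bigl(\|D\psi\|^2+\bigl(\eta^p|\Lambda|+\textstyle\sum_xq_x\bigr)\|\psi\|^2\Bigr).
\end{align*}
The resolvent identity gives $(1)$. Summing (\ref{graph}) over $x$ gives $\bigl\|\|u\|_p^{p/2}\psi\bigr\|^2\leq2\|D\psi\|^2+C\|\psi\|^2$, which implies $(2)$.
\end{proof}

\section{Gauge group equivariant $KK$-theory and the problem}\label{sec KK}

\subsection{Properties of gauge groups}

We fix a Riemannian metric of volume one on $M$. For an integer $k>d/2+2$, called the {\bf level}, let $\G_k$ be the group of gauge transformations of Sobolev class $L^2_k$, and let $\A_k$ be the space of connections of class $L^2_{k-1}$. The action of $\G_k$ on $\A_k$ is continuous and affine. For a subgroup $\Gamma\subseteq\G$, let $\Gamma_k$ be its closure in $\G_k$.

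The letter $Y$ denotes a point, $\A$ or $\A\times\A$, and $Y_k$ is the corresponding completion. The Rellich theorem has the following consequence.
\begin{itemize}
\item[(R)] There is an increasing sequence of compact sets $\Omega_j\subseteq\Gamma_k\times Y_k$ such that every compact subset of $\Gamma_{k+1}\times Y_{k+1}$ lies in one of them.
\end{itemize}
Thus a diagonal argument over compact sets costs one derivative. We also need the slice theorem.

\begin{fact}[\cite{KR,MV,RSV}]\label{slice}
Let $\Gamma=\G$ or $\G_*$. The space $\A_k/\Gamma_k$ is separable and metrizable. The stabilizer $K$ of a connection is compact, and it embeds in $G$ by evaluation at the base point. The connection has an invariant open neighborhood with a continuous equivariant map to $\Gamma_k/K$. For $\Gamma=\G_*$, the quotient map is a principal bundle over a Hilbert manifold.
\end{fact}

Choose countably many such maps $\varpi_i:O_i\to\Gamma_k/K_i$, and a locally finite invariant partition of unity $\varrho_i$ on $\A_k$ with supports in $O_i$. For $\omega\in\A_k$, define a probability measure on $\Gamma_k$ by
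\begin{equation}\label{cutoff}
\mu_\omega=\sum_i\varrho_i(\omega)\cdot\bigl(\text{normalized Haar measure on the coset }\varpi_i(\omega)\bigr).
\end{equation}
These measures substitute for a cut-off function. They satisfy $\mu_{g\omega}=g\mu_\omega$. When $\omega$ stays in a compact set, so do the supports of $\mu_\omega$. If $f$ is a continuous map from $\Gamma_k\times\A_k$ to a Banach space, then $\int f(g,\omega)d\mu_\omega(g)$ is continuous in $\omega$.

\subsection{The equivariant groups}

A {\bf $\Gamma$-algebra} is a separable graded $C^*$-algebra with a point-norm continuous action of $\Gamma_k$ for some $k$. Let $A$ and $B$ be $\Gamma$-algebras, and let $k$ be large.

Let $E$ be a countably generated graded Hilbert $B$-module with a continuous even action of $\Gamma_k$. For a family $T$ on $Y_k$, put $(g\cdot T)_y=g(T_{g^{-1}y})$. This is a family on $\Gamma_k\times Y_k$. A {\bf bimodule over $Y$} is a pair $(E,\pi)$, where $\pi$ is a graded $*$-homomorphism from $A$ to the families on $Y_k$, such that $g\cdot\pi(a)=\pi(g(a))$.

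A family $T$ is {\bf locally compact} if $\pi(a)T$ and $T\pi(a)$ are compact families for all $a$. Let $\fra{D}$ be the $C^*$-algebra of families $T$ on $Y_k$ such that all $[T,\pi(a)]$ are compact families, and $g\cdot T-T$ is a locally compact family on $\Gamma_k\times Y_k$. The locally compact families on $Y_k$ form an ideal $\fra{K}\subseteq\fra{D}$.

\begin{dfn}
A {\bf Kasparov $(A,B)$-module over $Y$} of level $k$ is a bimodule $(E,\pi)$ with an odd self-adjoint $F\in\fra{D}$ such that $1-F^2\in\fra{K}$. A homotopy is a Kasparov $(A,B[0,1])$-module over $Y$. The inductive limit over $k$ of the groups of homotopy classes is denoted by $\RKK_\Gamma(Y;A,B)$. When $Y$ is a point, we write $\KK_\Gamma(A,B)$.
\end{dfn}

For a point and a fixed $k$, this is the usual definition of equivariant $KK$-theory, in the form used in \cite{T1}. The following standard rules \cite[Section 17]{Bla} are proved by explicit formulas, which apply without change.
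\begin{itemize}
\item[(K1)] A module with $F^2=1$, $[F,\pi(a)]=0$ and $g\cdot F=F$ has class zero. So does a module with $\pi=0$. Changing $F$ by an element of $\fra{K}$ does not change the class.
\item[(K2)] Two operators $F,F'$ on one bimodule have the same class if $FF'+F'F\geq0$ in $\fra{D}/\fra{K}$.
\item[(K3)] One can arrange that $\|F\|\leq1$ by functional calculus, and then that $F^2=1$ by a dilation to $(E\oplus E^{\rm op},\pi\oplus0)$. Both steps preserve independence of $y$.
\end{itemize}

A module over a point is a module over $\A$ which does not depend on the connection. This defines $\Fam:\KK_\Gamma(A,B)\to\RKK_\Gamma(\A;A,B)$. The precise form of Problem \ref{problem} is to construct an inverse of $\Fam$.

\begin{cau}
We work with the inductive limit, as in \cite{T2}. We make no claim about actions which are continuous only in the $C^\infty$-topology. We also do not construct crossed products by $\G$, so our index map takes values in a Kasparov group rather than in the $K$-theory of a group $C^*$-algebra. No general theory of Kasparov products for $\G$ is used below.
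\end{cau}

\subsection{Asymptotic modules}\label{sec asymptotic}

We replace Kasparov modules by cycles whose products are given by a formula. The model is the pair $c=(1+D^2)^{-1}$, $b=D(1+D^2)^{-1}$, which satisfies $b^2=c-c^2$.

\begin{dfn}
An {\bf asymptotic module} $\xi$ over $Y$, of level $k$, consists of the following data:
\begin{itemize}
\item a pair $(E,\pi)$, and actions $U_t$ of $\Gamma_k$ on $E$ for $t\geq0$, jointly continuous in $(t,g,e)$, each of which makes $(E,\pi)$ a bimodule over $Y$;
\item self-adjoint compact families $c$ and $b$ on $[0,\infty)\times Y_k$, with $c$ even and $b$ odd.
\end{itemize}
For each $a\in A$, we require the six {\bf defects}
$$[c,\pi(a)],\quad[b,\pi(a)],\quad\pi(a)(bc-cb),\quad\pi(a)(b^2-c+c^2),\quad\pi(a)(g\cdot c-c),\quad\pi(a)(g\cdot b-b)$$
to tend to zero as $t\to\infty$, uniformly on compact subsets of $\Gamma_k\times Y_k$. At time $t$, the group acts through $U_t$. We say that $\xi$ is {\bf stationary} if $U_t$ does not depend on $t$.
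\end{dfn}

A {\bf clock} for $\xi$ is a homeomorphism $\psi$ of $[0,\infty)$ with the following property. For every $L>0$ and $X\in\{b,c\}$,
\begin{equation}\label{clock}
\sup_{t':\,|\psi(t')-\psi(t)|\leq L}\bigl\|U_{t'}(g)X_{t',y}U_t(g)^{-1}-U_t(g)X_{t,y}U_t(g)^{-1}\bigr\|\longrightarrow0\qquad(t\to\infty),
\end{equation}
uniformly on compact subsets of $\Gamma_{k+1}\times Y_{k+1}$. Clocks exist. Indeed, $U_{t'}(g)X_{t',y}U_t(g)^{-1}$ is norm-continuous in all variables, as one checks on rank one operators. So there is $\delta_j\in(0,1)$ such that the norm in (\ref{clock}) is at most $1/j$ for $t\in[j,j+1]$, $|t'-t|\leq\delta_j$ and $(g,y)\in\Omega_j$. It suffices to take $\psi$ with slope at least $j/\delta_j$ on $[j-1,j+2]$.

Grade $\ell^2(\bb{N})$ by the parity of the index $i\geq0$, and let $e_{ii}$ be the diagonal matrix units. Let $S_0$ exchange the basis vectors $2n$ and $2n+1$. Let $S_1$ exchange $2n+1$ and $2n+2$, and kill the vector $0$. Put $\Delta=|S_1-S_0|$, so that $0\leq\Delta\leq2$. Modulo compact operators, $S_0^2=S_1^2=1$, $S_0S_1+S_1S_0=2-\Delta^2$, and $\Delta$ commutes with $S_0$ and $S_1$.

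\begin{dfn-pro}\label{class}
Given $\xi$ and a clock $\psi$, put $t_i=\psi^{-1}(\lfloor i/2\rfloor)$. Equip $\ell^2(\bb{N})\otimes E$ with the action $\bigoplus_iU_{t_i}$, the representation $1\otimes\pi$, and the operators $\mathbf{c}=\sum e_{ii}\otimes c_{t_i}$ and $\mathbf{b}=\sum e_{ii}\otimes b_{t_i}$. Then
$$\Theta=S_0+\re\bigl((S_1-S_0)\mathbf{c}+\Delta\mathbf{b}\bigr)$$
defines a Kasparov module over $Y$ of level $k+1$. Its class $[\xi]$ does not depend on the clock. It is additive, and it vanishes if $b=c=0$. It is unchanged by homeomorphic changes of the time variable and by homotopies, that is, by asymptotic modules with coefficients in $B[0,1]$.
\end{dfn-pro}

\begin{proof}
A bounded band matrix is a compact family if its entries are compact families which tend to zero, uniformly on compact sets, as $i\to\infty$. Let $N$ be a bounded scalar band matrix. By (\ref{clock}) with $g=1$, the commutators $[N,\mathbf{c}]$ and $[N,\mathbf{b}]$ are compact families. By (\ref{clock}) and the decay of the defects, $N\mathbf{c}$ and $N\mathbf{b}$ lie in $\fra{D}$. Both assertions pass to norm limits of band matrices, such as $\Delta$. Since $S_0$ is invariant, $\Theta\in\fra{D}$.

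If $N$ is compact, then $N\mathbf{c}$ and $N\mathbf{b}$ are compact families. Also $\mathbf{b}\mathbf{c}-\mathbf{c}\mathbf{b}$ and $\mathbf{b}^2-\mathbf{c}+\mathbf{c}^2$ lie in $\fra{K}$. Hence, modulo $\fra{K}$,
$$\Theta^2\equiv1-\Delta^2\mathbf{c}+\Delta^2\mathbf{c}^2+\Delta^2\mathbf{b}^2\equiv1.$$

Let $\psi'$ be another clock. Then $\psi+\varsigma\psi'$ satisfies (\ref{clock}) uniformly in $\varsigma\in[0,1]$. Its times $t_i$ are continuous in $\varsigma$ and tend to infinity uniformly. This gives a homotopy between the Kasparov modules for $\psi$ and for $\psi+\psi'$, and we can argue in the same way with $\psi'$. A change of time amounts to a change of clock. A clock for a homotopy is a clock for both of its ends. Finally, if $b=c=0$, then $\Theta=S_0$ and (K1) applies.
\end{proof}

Conversely, let $(E,\pi,F)$ be a Kasparov module over $Y$ with $F^2=1$. There is a continuous even approximate unit $0\leq e_t\leq1$ of $\ca{K}(E)$, independent of $y$, such that $g(e_t)-e_t\to0$ and $[e_t,\pi(a)]\to0$ uniformly on compact sets of level $k+1$. This follows from the usual convexity argument. For any approximate unit $e_n$, both $e_n$ and $g(e_n)$ are approximate units of $C(\Omega_j,\ca{K}(E))$, and $\pi(a)$ is a multiplier of that algebra. So the two expressions tend to zero weakly, and suitable convex combinations tend to zero in norm. A diagonal choice and linear interpolation give $e_t$.

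\begin{pro}\label{inverse}
Put $F_t=(1-e_t)F(1-e_t)$, $c_t=1-F_t^2$ and $b_t=F_tc_t^{1/2}$. These define a stationary asymptotic module $\xi_F$, and $[\xi_F]=[E,\pi,F]$.
\end{pro}

\begin{proof}
Both $F_t-F$ and $c$ are compact families, and hence so is $b$. By the choice of $e_t$, the families $[F_t,\pi(a)]$ and $\pi(a)(g\cdot F_t-F_t)$ tend to zero uniformly on compact sets. The same follows for continuous functions of $F_t$. So $\xi_F$ is an asymptotic module.

Choose a clock such that also $\|e_{t_{i+1}}-e_{t_i}\|\to0$. Put $\mathbf{F}=\sum e_{ii}\otimes F_{t_{i+1}}\in\fra{D}$ and $\mathbf{r}=(1-\mathbf{F}^2)^{1/2}$. The operator $\mathbf{F}$ anticommutes with $S_1$, and it anticommutes with $S_0$ modulo compact families. Therefore $\Theta'=\mathbf{F}+\mathbf{r}S_1$ defines a Kasparov module, and modulo compact families
$$\Theta\equiv\mathbf{F}^2S_0+\mathbf{r}^2S_1+\mathbf{F}\mathbf{r}\Delta,\qquad\Theta\Theta'+\Theta'\Theta\equiv\mathbf{r}\bigl(2+\mathbf{F}^2\Delta(2-\Delta)\bigr)\geq0.$$
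By (K2), $\Theta$ and $\Theta'$ have the same class. Now $\Theta'$ is the direct sum of $F_0$, on the summand $i=0$, and an operator $\Theta''$ on the remaining summands. There we have $\Theta''S_1+S_1\Theta''=2\mathbf{r}\geq0$, so $\Theta''$ has class zero by (K1) and (K2). Finally $F_0-F$ is a compact family.
\end{proof}

\subsection{Spectral families}

Our Dirac operator will be an object of the following kind.

\begin{dfn}
A {\bf spectral family} $\gamma$ of level $l$ consists of a separable graded Hilbert space $H$, even unitary representations $U_t$ of $\G_l$ which are strongly continuous in $(t,g)$, and graded $*$-homomorphisms $\gamma_t:\scr{S}\to\ca{K}(H)$ which are point-norm continuous in $t\geq0$. We require that
$$U_t(g)\gamma_t(f)U_t(g)^{-1}-\gamma_t(f)\longrightarrow0$$
for each $f$, uniformly on compact subsets of $\G_l$. Homotopy is the equivalence relation generated by adding summands with $\gamma_t=0$, and by continuous deformations for which this limit is uniform in the parameter. The {\bf unit} is $H=\bb{C}$ with the trivial action and $\gamma_t(f)=f(0)$.
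\end{dfn}

Let $c_\gamma$ and $b_\gamma$ be the images of $(1+X^2)^{-1}$ and $X(1+X^2)^{-1}$ under $\gamma_t$. For an asymptotic module $\xi$, define $\xi\otimes\gamma$ on $(E\otimes H,\pi\otimes1)$, with the diagonal actions, by
\begin{equation}\label{product}
c'=c\otimes c_\gamma,\qquad b'=b\otimes c_\gamma^{1/2}+c\otimes b_\gamma.
\end{equation}

\begin{lem}\label{unit}
$\xi\otimes\gamma$ is an asymptotic module. If $\gamma$ is homotopic to the unit, then $[\xi\otimes\gamma]=[\xi]$.
\end{lem}

\begin{proof}
Since $b_\gamma^2=c_\gamma-c_\gamma^2$, we have $b'c'-c'b'=(bc-cb)\otimes c_\gamma^{3/2}$ and
$$b'^2-c'+c'^2=(b^2-c+c^2)\otimes c_\gamma+(bc-cb)\otimes c_\gamma^{1/2}b_\gamma.$$
The other four defects clearly tend to zero. Tensoring with the unit does not change $\xi$, so the last assertion follows from Definition-Proposition \ref{class}.
\end{proof}

\section{The space of connections}\label{sec connections}

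In this section a level $k$ is given. We put
$$k'=k+d+2,\qquad m=k'+d+2,\qquad l=m+d+2,$$
and we choose $\kappa$ so that $p=4\kappa+2>d$. Bounded subsets of $\G_l$ are bounded in $C^{m+1}$.

\subsection{From jets to connections}

Let $W$ be the vector bundle associated with a faithful unitary representation of $G$. Embed it isometrically in $M\times\bb{C}^N$. Extending by the identity on $W^\perp$, we regard gauge transformations as maps $M\to U(N)$.

Choose vector fields $X_1,\ldots,X_r$ which span every tangent space. For $s:M\to\bb{C}^N$ put $\mathsf{j}^1s=(s,X_1s,\ldots,X_rs)$. By the Leibniz rule,
$$\mathsf{j}^1(gs)=\mathsf{J}^1(g)\,\mathsf{j}^1s,\qquad\mathsf{J}^1(g)=\begin{pmatrix}g&0\\(X_ig)_i&1_r\otimes g\end{pmatrix},$$
and $\mathsf{J}^1$ is multiplicative on matrix-valued functions. Iterate this construction $m$ times. We obtain a differential operator $\mathsf{j}$ with values in $\mathsf{V}=(\bb{C}\oplus\bb{C}^r)^{\otimes m}\otimes\bb{C}^N$, and a homomorphism $\mathsf{J}$ with $\mathsf{j}(gs)=\mathsf{J}(g)\mathsf{j}s$.

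Let $\mathsf{V}_i$ be the part of $\mathsf{V}$ with $i$ factors $\bb{C}^r$. The component of $\mathsf{j}s$ in $\mathsf{V}_i$ consists of the derivatives $X_{a_1}\cdots X_{a_i}s$. In the notation of Section \ref{sec finite}, $\mathsf{J}$ is a homomorphism $\G_l\to C^1(M,\mathsf{T})$. Hence $\G_l$ acts affinely on $L^p(M,\fra{n})$ by
$$(g*v)(x)=\mathsf{J}(g)(x)*v(x).$$
An element of $L^p(M,\fra{n})$ should be thought of as a field of jets of connections, with no compatibility between different points.

\begin{pro}\label{smoothing}
There is a $\G_l$-equivariant map $\Psi:L^p(M,\fra{n})\to\A_{k'+1}$ which is Lipschitz on bounded sets.
\end{pro}

\begin{proof}
Give $\ca{W}=L^2_m(M,\bb{C}^N)$ the equivalent Hilbert norm $\|\mathsf{j}s\|_{L^2}$. Define $T_v:\ca{W}\to L^2(M,\mathsf{V})$ by $T_vs=(1+v)\mathsf{j}s$. The definition of the action gives
\begin{equation}\label{Tv}
T_{g*v}(gs)=\sigma(\mathsf{J}(g))\,T_vs.
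\end{equation}
Since $v$ kills $\mathsf{V}_m$, the term $v\,\mathsf{j}s$ involves only derivatives of order less than $m$. Put $1/p'=1/2-1/p$. As $p>d$, the inclusion $L^2_m\subseteq L^{p'}_{m-1}$ is compact. By the H\"older inequality and Ehrling's lemma, for every $\delta>0$,
$$\|v\,\mathsf{j}s\|_{L^2}\leq\|v\|_{L^p}\bigl(\delta\|s\|_{\ca{W}}+C_\delta\|s\|_{L^2}\bigr).$$
The $\mathsf{V}_0$-component of $T_vs$ is $s$, so $\|s\|_{L^2}\leq\|T_vs\|$. It follows that $T_v$ is bounded above and below, uniformly for $v$ in a bounded set. Thus $Q_v=T_v^*T_v$ is invertible on $\ca{W}$, and $v\mapsto Q_v^{-1}$ is Lipschitz on bounded sets.

By the Sobolev embedding, the evaluation $\ev_x:\ca{W}\to\bb{C}^N$ is of class $C^{k'+1}$ in $x$ for the operator norm. Consider the reproducing kernel
$$K_v(x,y)=\ev_xQ_v^{-1}\ev_y^*\in C^{k'+1}(M\times M,M_N(\bb{C})).$$
The matrices $K_v(y,y)$ are positive definite, uniformly for bounded $v$. By (\ref{Tv}), $Q_{g*v}^{-1}=gQ_v^{-1}g^*$, where the adjoint is taken in $\ca{W}$. Therefore $K_{g*v}(x,y)=g(x)K_v(x,y)g(y)^{-1}$. Consequently the $1$-form
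$$a_v(y)=-\bigl(d_xK_v(x,y)\bigr)\big|_{x=y}\,K_v(y,y)^{-1}$$
is of class $C^{k'}$, and it satisfies $a_{g*v}=ga_vg^{-1}-dg\,g^{-1}$. As a map to $C^{k'}$, $v\mapsto a_v$ is Lipschitz on bounded sets.

Compress the connection $d+a_v$ to a linear connection $\nabla^v$ on $W$. Let ${\rm pr}:{\rm End}(W)\to\ad P$ be the real orthogonal projection. For a $G$-connection $\nabla^0$, put $\Psi(v)=\nabla^0+{\rm pr}(\nabla^v-\nabla^0)$. This does not depend on $\nabla^0$, and so it is equivariant.
\end{proof}

By the Rellich theorem, the sets
\begin{equation}\label{Cj}
C_j=\text{closure in $\A_{k'}$ of }\Psi\bigl(\{v:\|v\|_{L^p}\leq(j+2)^{m+1}\}\bigr),\qquad j\geq0,
\end{equation}
are compact in $\A_{k'}$, and hence in $\A_k$.

\subsection{Finite-dimensional models}\label{sec lattice}

Let $1\geq\delta_0\geq\delta_1\geq\cdots$ be positive numbers. For each $j$, choose a finite set $\Lambda_j\subseteq M$ and a continuous partition of unity $(\varphi_x)_{x\in\Lambda_j}$, with $\varphi_x\neq0$ supported within distance $\delta_j$ of $x$. Let $\Lambda$ be the disjoint union of the $\Lambda_j$. For $x\in\Lambda_j$ and $t\geq0$, put
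$$\chi_x(t)=\max(0,1-|t-j|),\qquad q_x(t)=\chi_x(t)\int_M\varphi_x.$$
Then $\sum_x\chi_x(t)\varphi_x=1$ and $\sum_xq_x(t)=1$. Put $R=R(t)=1+t$. For $u=(u_x)\in\fra{n}^\Lambda$, define
$$v_x=\bigl(q_x(t)^{-1/p}u_x\bigr)^{[R]},\qquad\iota_t(u)=\sum_{x:\,q_x(t)>0}\chi_x(t)\varphi_x\,v_x,\qquad\omega_t(u)=\Psi(\iota_t(u)).$$
For $t\in[j,j+1]$, these depend only on the coordinates in $\Lambda_j\sqcup\Lambda_{j+1}$. They are continuous in $(t,u)$, because $\chi_x$ enters through the positive power $\chi_x^{1-1/p}$. Let $g\in\G_l$ act on these coordinates by
$$(\alpha_t(g)u)_x=\alpha_{q_x(t)^{1/p},\,1/R}\bigl(\mathsf{J}(g)(x)\bigr)u_x.$$

\begin{lem}\label{lattice}
There are constants $L_j$, independent of all the choices in this subsection, with the following property. Let $t\in[j,j+1]$, and let $u\in\fra{n}^{\Lambda_j\sqcup\Lambda_{j+1}}$ satisfy $\|u\|_p\leq R(t)$. Then $\omega_t(u)\in C_j$, and
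$$\bigl\|g\,\omega_t(\alpha_t(g)^{-1}u)-\omega_t(u)\bigr\|_{\A_{k'}}\leq L_j\delta_j\qquad\text{whenever }\|g\|_{L^2_l}\leq j.$$
\end{lem}

\begin{proof}
By Jensen's inequality, $\|\iota_t(u)\|_{L^p}^p\leq\sum q_x|v_x|^p\leq R^{mp}\|u\|_p^p$. This proves the first assertion.

By (\ref{scaling}), applying $\alpha_t(g)^{-1}$ replaces $v_x$ by $\mathsf{J}(g)(x)^{-1}*v_x$. The action $*$ is affine, so at a point $y\in M$,
$$\bigl(g*\iota_t(\alpha_t(g)^{-1}u)-\iota_t(u)\bigr)(y)=\sum_x\chi_x(t)\varphi_x(y)\Bigl[\bigl(\mathsf{J}(g)(y)\mathsf{J}(g)(x)^{-1}\bigr)*v_x-v_x\Bigr].$$
Where $\varphi_x(y)\neq0$, the bracket has norm at most $C\delta_j(1+|v_x|)$, with $C$ depending only on $j$. By Jensen's inequality again, the $L^p$-norm of the sum is at most $C\delta_j(1+R^{m+1})$. Now apply Proposition \ref{smoothing}.
\end{proof}

\subsection{An $L^2$-space}\label{sec L2}

The maps $\omega_t$ are only approximately equivariant. To represent a coefficient algebra, we need a Hilbert space on which functions on $\A$ act in an exactly covariant way.

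\begin{lem}\label{measure}
There is a Borel probability measure $\nu_0$ on $\G_k$ such that $g\nu_0\to\nu_0$ in total variation as $g\to1$ in $\G_{k'}$.
\end{lem}

\begin{proof}
Define the Sobolev norms $\|\cdot\|_k$ on sections of $\ad P$ by the powers of $(1+\nabla^*\nabla)^{1/2}$, for a smooth connection $\nabla$. Let $P_j$ be the spectral projection of this operator for $[1,2^j]$. Its rank $n_j$ is at most $C2^{jd}$. Put $\epsilon_j=2^{-j}\epsilon$ for a small $\epsilon>0$. Let $X_1,X_2,\ldots$ be independent random sections, with $X_j$ uniformly distributed on the ball $\|X\|_k\leq\epsilon_j$ in the range of $P_j$. The product $e^{X_1}e^{X_2}\cdots$ converges in $\G_k$. Let $\nu_0$ be its law.

Write $e^Xe^Y=e^{X+Y+Q_1(X,Y)}$ and $e^{X+Y}=e^Xe^{Y+Q_2(X,Y)}$. Every term of the series $Q_i$ contains both $X$ and $Y$. By the standard product estimates in Sobolev spaces, for small $\|X\|_k$ and $\|Y\|_k$,
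$$\|Q_i\|_k\leq C\|X\|_k\|Y\|_k,\qquad\|Q_i\|_{k'}\leq C\bigl(\|X\|_{k'}\|Y\|_k+\|X\|_k\|Y\|_{k'}\bigr),$$
and $Y\mapsto Q_1(X,Y)$ is $C\|X\|_k$-Lipschitz for $\|\cdot\|_k$.

Let $g=e^{Z_0}$, with $h_0=\|Z_0\|_{k'}$ small. Define recursively
$$Y_j=Z_{j-1}+Q_1(Z_{j-1},X_j),\quad X_j'=X_j+P_jY_j,\quad Y_j'=(1-P_j)Y_j,\quad Z_j=Y_j'+Q_2(X_j',Y_j').$$
Then $e^{Z_{j-1}}e^{X_j}=e^{X_j'}e^{Z_j}$. Put $n=k'-k=d+2$ and $h_j=\max(\|Z_j\|_{k'},2^{jn}\|Z_j\|_k)$.

Suppose that $2\|Z_{j-1}\|_k\leq\epsilon_j$. Then $\|Y_j\|_k\leq\epsilon_j$ and $\|X_j'\|_k\leq2\epsilon_j$. We have $\|\cdot\|_{k'}\leq2^{jn}\|\cdot\|_k$ on the range of $P_j$, and the reverse inequality on its kernel. Hence
$$2^{jn}\|Y_j'\|_k\leq\|Y_j'\|_{k'}\leq\|Y_j\|_{k'}\leq(1+C\epsilon_j)h_{j-1},\qquad h_j\leq(1+C\epsilon_j)\|Y_j'\|_{k'}.$$
The product $\prod(1+C\epsilon_j)^2$ converges. So if $h_0$ is small enough, the supposition holds for all $j$ by induction, and $\|Z_j\|_k\leq Ch_02^{-jn}$. In particular,
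$$g\,e^{X_1}e^{X_2}\cdots=e^{X_1'}e^{X_2'}\cdots.$$

Fix $X_1,\ldots,X_{j-1}$, and hence $Z_{j-1}$. The map $X_j\mapsto X_j'-X_j$ has sup norm and Lipschitz constant at most $\delta=Ch_02^{-jn}<\epsilon_j$. So $X_j\mapsto X_j'$ is injective, has Jacobian at least $(1-\delta)^{n_j}$, and sends the ball of radius $\epsilon_j-\delta$ into the ball of radius $\epsilon_j$. The conditional law of $X_j'$ and the law of $X_j$ therefore have common mass at least
$$(1-\delta)^{n_j}(1-\delta/\epsilon_j)^{n_j}\geq1-2n_j\delta/\epsilon_j\geq1-Ch_02^{-j}.$$
Summing over $j$, the laws of the sequences $(X_j')$ and $(X_j)$ differ by at most $Ch_0$ in total variation. The same is then true of $g\nu_0$ and $\nu_0$.
\end{proof}

\begin{dfn-pro}\label{L2}
There is a $\G_{k'}$-quasi-invariant Borel probability measure $\nu$ on $\A_k$ such that the natural unitary representation $\lambda$ of $\G_{k'}$ on $L^2(\A_k,\nu)$ is continuous. There are unit vectors $\zeta_{\rho,\omega}\in L^2(\A_k,\nu)$, continuous in $(\rho,\omega)\in(0,\infty)\times\A_{k'}$, with the following properties.

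$(1)$ $\lambda(g)\zeta_{\rho,\omega}=\zeta_{\rho,g\omega}$ for $g\in\G_{k'}$.

$(2)$ For $\omega$ in a compact subset of $\A_{k'}$, the vector $\zeta_{\rho,\omega}$ is supported within distance $C\rho$ of $\omega$ in $\A_k$, where $C$ depends only on that subset.
\end{dfn-pro}

\begin{proof}
Take dense sequences $g_i\in\G_{k'}$ and $\omega_j\in\A_k$, indexed by $i,j\geq1$. By Lemma \ref{measure}, the map $g\mapsto g\nu_0$ is continuous in total variation. So every $g\nu_0$ is absolutely continuous with respect to $\nu_1=\sum2^{-i}g_i\nu_0$, and $\nu_1$ is quasi-invariant. Let $\nu$ be the sum of the images of $2^{-j}\nu_1$ under the orbit maps $h\mapsto h\omega_j$. It is quasi-invariant, it has full support, and $g\mapsto g\nu$ is continuous in total variation. It follows that $g\mapsto g(f\nu)$ is continuous for bounded continuous $f$. Hence the action on densities in $L^1(\nu)$ is continuous. The inequality $\|\sqrt f-\sqrt{f'}\|_2^2\leq\|f-f'\|_1$ gives the continuity of $\lambda$.

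Let $f_{\rho,\omega}$ be the probability density proportional to $\omega'\mapsto\max(0,\rho-\|\omega'-\omega\|_{\A_k})$. Using the measures (\ref{cutoff}) of level $k'$, put
$$\zeta_{\rho,\omega}=\Bigl(\int g_*f_{\rho,g^{-1}\omega}\,d\mu_\omega(g)\Bigr)^{1/2}.$$
Continuity and $(1)$ follow from the properties of $\mu_\omega$. For $(2)$, note that the elements of a compact subset of $\G_{k'}$ act on $\A_k$ with bounded Lipschitz constants.
\end{proof}

\section{The Dirac family and the index theorem}\label{sec main}

\subsection{The Dirac family}

We keep the notation of Section \ref{sec connections}. Let $E$ be a Hilbert module, let $H$ be a Hilbert space, and put $\ca{H}=L^2(\A_k,\nu)\otimes H$. A family $h:\A_k\to\ca{L}(E)$ acts by multiplication on $E\otimes\ca{H}$. We denote this operator by $\widehat h$. Given positive numbers $r_j$, we put
$$|h|_j=\sup\|h(\omega')\|,\qquad\osc_j(h)=\sup\|h(\omega')-h(\omega)\|,$$
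where $\omega\in C_j$ and $\|\omega'-\omega\|_{\A_k}\leq r_j$. It is essential that the sets $C_j$ were fixed in (\ref{Cj}), before the $r_j$ are chosen.

\begin{dfn-thm}\label{Dirac}
For every sequence $r_j>0$, there is a spectral family $\gamma$ of level $l$ on a space $\ca{H}=L^2(\A_k,\nu)\otimes H$, with actions of the form $\lambda\otimes U_t$, which has the following properties. We call it a {\bf Dirac family}.

$(1)$ $\gamma$ is homotopic to the unit.

$(2)$ For each homogeneous $f\in\scr{S}$, there is a function $\varepsilon_f(t)\to0$ such that
\begin{align*}
\|\widehat h\,\gamma_t(f)\|&\leq\|f\|\,|h|_j+\varepsilon_f(t)\|h\|_\infty,\\
\|[\widehat h,\gamma_t(f)]\|&\leq4\|f\|\,\osc_j(h)+\varepsilon_f(t)\|h\|_\infty,
\end{align*}
for all $t\in[j,j+1]$, all $E$, and all homogeneous compact families $h:\A_k\to\ca{K}(E)$.
\end{dfn-thm}

\begin{proof}
{\it Step 1: the parameters.} We make four choices, in this order. In each condition, $t$ runs over $[j,j+1]$.
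\begin{itemize}
\item[(a)] Choose a continuous $\rho(t)>0$ such that, for $\omega\in C_j$, the vector $\zeta_{\rho(t),\omega}$ is supported within distance $r_j$ of $\omega$.
\item[(b)] Choose the numbers $\delta_j$ such that $\|\zeta_{\rho(t),\omega'}-\zeta_{\rho(t),\omega}\|\leq1/(j+1)$ whenever $\omega\in C_j$ and $\|\omega'-\omega\|_{\A_{k'}}\leq L_j\delta_j$. Then fix the data of Section \ref{sec lattice}.
\item[(c)] Choose a smooth probability density $\phi_j$ on $\fra{n}^{\Lambda_j\sqcup\Lambda_{j+1}}$ with compact support so small that $\|\omega_t(u-u')-\omega_t(u)\|_{\A_k}\leq r_j$ for $\|u\|_p\leq j+2$ and $u'\in{\rm supp}\,\phi_j$. Let $L_j'$ be the sum of the $L^1$-norms of the partial derivatives of $\phi_j$.
\item[(d)] For $x\in\Lambda_i$, put $\vartheta_x(t)=\min(1,\max(0,2-|t-i|))$. Let $\Lambda(t)$ be the finite set where $\vartheta_x(t)>0$. Choose a continuous $\eta(t)\in(0,1]$ with $\eta^p|\Lambda(t)|\leq1$ and $\eta L_j'\leq1/(j+1)$.
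\end{itemize}
Note that $\vartheta_x(t)=1$ for $x\in\Lambda_j\sqcup\Lambda_{j+1}$ and $t\in[j,j+1]$.

\smallskip
{\it Step 2: the oscillators.} Let $H=\bigotimes_{x\in\Lambda}H_0$ be the infinite graded tensor product with respect to the vectors $\vac$. It contains $H(t)=\bigotimes_{x\in\Lambda(t)}H_0$. With $z_x=q_x(t)^{1/p}/\eta(t)$, put
$$U_t(g)=\bigotimes_{x\in\Lambda}U_{z_x,\,\vartheta_x(t)/R(t)}\bigl(\mathsf{J}(g)(x)\bigr),\qquad D_t=\eta(t)^{p/2}\sum_{x\in\Lambda(t)}\vartheta_x(t)^{-1}\ca{B}_x.$$
The factors of $U_t(g)$ with $x\notin\Lambda(t)$ fix $\vac$. So $U_t(g)$ is well defined, preserves $H(t)$, and is strongly continuous in $(t,g)$. By (\ref{scaling}), it moves the coordinates $u_x=\eta w_x$, for $x\in\Lambda_j\sqcup\Lambda_{j+1}$, by the action $\alpha_t(g)$ of Section \ref{sec lattice}. Let $\gamma_t^0(f)$ be $f(D_t)$ on $H(t)$, and zero on the orthogonal complement.

To see that $\gamma_t^0(f)$ is continuous, take a finite set $\Lambda'$. Consider $f(\sum_{x\in\Lambda'}a_x\ca{B}_x)$ for $a_x\in(0,\infty]$, where $a_x=\infty$ means projection to $\vac$ in the factor $x$. The joint eigenspaces of the $\ca{B}_x^2$ are finite-dimensional and reduce every $\ca{B}_x$. On the one with eigenvalues $\theta_x$, the square of the operator is $\sum a_x^2\theta_x$. So the expression is continuous in $(a_x)$ on each eigenspace. If the $a_x$ are bounded below, it is uniformly small outside finitely many eigenspaces. This proves norm continuity.

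Proposition \ref{many sites} (1), with $s=1/R(t)$, shows that $\gamma^0$ is a spectral family, since the resolvents generate $\scr{S}$. Let $\Pi_t$ be the indicator function of $\{\|u\|_p\leq R(t)\}$ in the coordinates $\Lambda_j\sqcup\Lambda_{j+1}$. Part (2) of the same proposition gives
\begin{equation}\label{localization}
\|(1-\Pi_t)\gamma_t^0(f)\|\longrightarrow0.
\end{equation}

Now replace $\vartheta_x/R$ by $\varsigma\vartheta_x/R$ in the definition of $U_t$. The estimate of Proposition \ref{many sites} is uniform in $\varsigma\in[0,1]$, so this is a homotopy. At $\varsigma=0$ the representation commutes with every $\ca{B}_x$. Next replace $D_t$ by $\varsigma^{-1}D_t$, and let $\varsigma\to0$. This is continuous by the argument above. It ends at $f(0)$ times the projection to the invariant vector $\bigotimes\vac$. Hence $\gamma^0$ is homotopic to the unit.

\smallskip
{\it Step 3: transport to $\A$.} Define even isometries $I_t:H\to\ca{H}$, $*$-strongly continuous in $t$, by
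$$(I_t\psi)(w)=\zeta_{\rho(t),\,\omega_t(\eta w)}\otimes\psi(w),\qquad\text{and put}\quad\gamma_t(f)=I_t\gamma_t^0(f)I_t^*.$$
By Definition-Proposition \ref{L2} (1), the operator $g(I_t)=(\lambda(g)\otimes U_t(g))I_tU_t(g)^{-1}$ is given by the same formula, with $\omega_t(u)$ replaced by $g\,\omega_t(\alpha_t(g)^{-1}u)$. By Lemma \ref{lattice} and (b),
$$\|(g(I_t)-I_t)\Pi_t\|\leq1/(j+1)\qquad\text{for }\|g\|_{L^2_l}\leq j.$$
Together with (\ref{localization}), this gives $(g(I_t)-I_t)\gamma_t^0(f)\to0$ uniformly on bounded sets. So $\gamma$ is a spectral family. The isometries $\cos\varsigma\oplus(\sin\varsigma)I_t:H\to H\oplus\ca{H}$, for $0\leq\varsigma\leq\pi/2$, satisfy the same estimate. They give a homotopy from $\gamma^0$ to $\gamma$, which proves $(1)$.

\smallskip
{\it Step 4: locality.} On the support of $\Pi_t$ we have $\omega_t(u)\in C_j$. By (a), $\|\widehat hI_t\Pi_t\|\leq|h|_j$. With (\ref{localization}), this gives the first inequality.

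Let $\widetilde h$ be multiplication on $E\otimes H$ by the convolution $(h\circ\omega_t)*\phi_j$, as a function of $u$. By (a) and (c),
$$\|(\widehat hI_t-I_t\widetilde h)\Pi_t\|\leq2\,\osc_j(h),$$
and the same holds for $h^*$. By (\ref{localization}), the commutator $[\widehat h,\gamma_t(f)]$ therefore differs from $I_t[\widetilde h,\gamma_t^0(f)]I_t^*$ by at most $4\|f\|\osc_j(h)+o(1)\|h\|_\infty$. The function $\widetilde h$ depends only on coordinates with $\vartheta_x=1$, and $\partial/\partial w=\eta\,\partial/\partial u$. So it preserves $E\otimes H(t)$ and its complement, and by (d),
$$\|[\widetilde h,D_t]\|\leq\eta^{p/2+1}L_j'\|h\|_\infty\leq\|h\|_\infty/(j+1).$$
Hence $\|[\widetilde h,\gamma_t^0(f)]\|=o(1)\|h\|_\infty$, first for resolvents and then for all $f$. None of the terms $o(1)$ depends on $h$ or $E$.
\end{proof}

\subsection{The index map}

Let $Y$ be a point or $\A$. Let $\xi=(E,\pi,c,b)$ be a stationary asymptotic module over $Y\times\A$, of level $k$. We integrate it along the factor $\A$.

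Choose a sequence $a_i$ of homogeneous elements with dense span in $A$, and take $\Omega_j\subseteq\Gamma_k\times Y_k$ as in (R). The sets $\Omega_j\times C_j$ are compact. So after a change of the time variable, we may assume that the defects for $a_0,\ldots,a_j$ have norm less than $1/j$ on $[j,j+1]\times\Omega_j\times C_j$, for every $j\geq1$. Then we can choose $r_j$ so small that the following hold for $t\in[j,j+1]$ and $(g,y)\in\Omega_j$:
\begin{itemize}
\item $|h|_j\leq1/j$ for each of these defects $h$;
\item $\osc_j(h)\leq1/j$ for $h=X$, $X\pi(a_i)$ and $\pi(a_i)X$, where $X\in\{b,c\}$ and $i\leq j$.
\end{itemize}
Let $\gamma$ be a Dirac family for these $r_j$.

\begin{dfn-thm}\label{cap}
The module $E\otimes\ca{H}$ with the diagonal actions, the representation $\widehat\pi$, and the operators
$$c'=\re\bigl(\widehat c\,c_\gamma\bigr),\qquad b'=\re\bigl(\widehat b\,c_\gamma^{1/2}+\widehat c\,b_\gamma\bigr)$$
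form an asymptotic module $\xi\cap\gamma$ over $Y$, of level $l$. If $\xi$ does not depend on the variable in $\A$, then $\xi\cap\gamma=\xi\otimes\gamma$.
\end{dfn-thm}

\begin{proof}
If $h$ is a family depending on further parameters, then $\widehat h$ is a family in those parameters, by dominated convergence. At every time $t$ we have $g\cdot\widehat h=\widehat{g\cdot h}$, because the action on $\ca{H}$ has the form $\lambda\otimes U_t$. So $(E\otimes\ca{H},\widehat\pi)$ is a bimodule over $Y$ for each $t$.

Since $\nu$ is tight, a compact operator $K$ on $\ca{H}$ is a norm limit of operators $1_{C'}K$, with $C'\subseteq\A_k$ compact. The restriction of a compact family $h$ to $C'$ lies in $C(C')\otimes\ca{K}(E)$, and it is norm-continuous in the other parameters. Hence $\widehat hK$ is a compact family, and so are $c'$ and $b'$.

Write $\approx$ for equality up to terms which tend to zero uniformly on compact subsets of $\Gamma_l\times Y_l$. By Definition-Theorem \ref{Dirac} (2) and the choice of $r_j$, we have $[\widehat h,\gamma_t(f)]\approx0$ for $h=X$, $X\pi(a)$ and $\pi(a)X$, where $a$ is one of the $a_i$. Also $g(\gamma_t(f))\approx\gamma_t(f)$. We can therefore compute as in a tensor product:
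\begin{align*}
[c',\widehat\pi(a)]&\approx[c,\pi(a)]^\wedge\,c_\gamma,\\
[b',\widehat\pi(a)]&\approx[b,\pi(a)]^\wedge\,c_\gamma^{1/2}\pm[c,\pi(a)]^\wedge\,b_\gamma,\\
b'c'-c'b'&\approx(bc-cb)^\wedge\,c_\gamma^{3/2},\\
b'^2-c'+c'^2&\approx(b^2-c+c^2)^\wedge\,c_\gamma+(bc-cb)^\wedge\,c_\gamma^{1/2}b_\gamma,\\
g\cdot c'-c'&\approx(g\cdot c-c)^\wedge\,c_\gamma,\\
g\cdot b'-b'&\approx(g\cdot b-b)^\wedge\,c_\gamma^{1/2}+(g\cdot c-c)^\wedge\,b_\gamma.
\end{align*}
Multiply the last four lines on the left by $\widehat\pi(a)$. Every term on the right then has the form $\widehat h\gamma_t(f)$, where $h$ is a defect of $\xi$. It tends to zero by the first inequality of Definition-Theorem \ref{Dirac} (2). By density, the defects of $\xi\cap\gamma$ tend to zero for all $a\in A$. The last assertion is clear from (\ref{product}).
\end{proof}

\subsection{The index theorem}

\begin{thm}\label{main}
For every subgroup $\Gamma\subseteq\G$ and all $\Gamma$-algebras $A$ and $B$, the map
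$$\Fam:\KK_\Gamma(A,B)\longrightarrow\RKK_\Gamma(\A;A,B)$$
is an isomorphism. Its inverse is given by $\Ind[\xi]=[\xi\cap\gamma]$, for a stationary asymptotic module $\xi$ over $\A$, with the time variable and the Dirac family $\gamma$ chosen as in the proof.
\end{thm}

\begin{proof}
{\it Surjectivity.} By (K3) and Proposition \ref{inverse}, every class in the target is $[\xi]$ for a stationary asymptotic module $\xi$ over $\A$. The gauge action is affine, so the maps
$$\A\times\A\to\A,\qquad(y,\omega)\mapsto(1-\varsigma)\omega+\varsigma y$$
are equivariant. Pulling $\xi$ back, we obtain a stationary asymptotic module $\Xi$ over $\A\times\A$ with coefficients in $B[0,1]$. Apply Definition-Theorem \ref{cap} to $\Xi$, integrating in $\omega$. The result is a homotopy of asymptotic modules over $Y=\A$.

At $\varsigma=0$, it does not depend on $y$, and it is the asymptotic module $\xi\cap\gamma$ over a point. At $\varsigma=1$, the module $\Xi$ does not depend on $\omega$, so we obtain $\xi\otimes\gamma$. By Lemma \ref{unit} and Definition-Theorem \ref{Dirac} (1),
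$$\Fam[\xi\cap\gamma]=[\xi\otimes\gamma]=[\xi].$$

{\it Injectivity.} Let $(E,\pi,F)$ be a Kasparov module over a point with $\Fam[E,\pi,F]=0$. At some level, there is a Kasparov $(A,B[0,1])$-module over $\A$, with operator $\ca{F}$, which joins the constant family $(E,\pi,F)$ to the zero module. By (K3), we may assume that $\ca{F}^2=1$. Form the asymptotic module $\xi_{\ca{F}}$ of Proposition \ref{inverse}. The approximate unit used there does not depend on the connection. So one end of $\xi_{\ca{F}}$ is a module $\xi_F$ which is constant on $\A$, and the other end is zero.

Apply Definition-Theorem \ref{cap} to $\xi_{\ca{F}}$, with $Y$ a point. We obtain a homotopy over a point from $\xi_F\otimes\gamma$ to zero. Hence
$$[E,\pi,F]=[\xi_F]=[\xi_F\otimes\gamma]=0\quad\text{in }\KK_\Gamma(A,B).\qedhere$$
\end{proof}

\section{Computations}\label{sec comp}

In this section $\Gamma$ is $\G$ or $\G_*$. We express the target of $\Fam$ in terms of homotopy theory.

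Let $E_0=B\otimes L^2(G\times[0,1])\otimes\bb{C}^{1|1}$. The group acts on $B$, and on $L^2(G)$ through evaluation at the base point. Let $\ca{Z}(A,B)$ be the set of \emph{non-equivariant} Kasparov $(A,B)$-modules $(E_0,\pi,F)$ with $F=F^*$ and $\|F\|\leq1$. Give it the weakest topology for which $F$ and all $\pi(a)$ are $*$-strongly continuous, and all $[F,\pi(a)]$ and $\pi(a)(1-F^2)$ are norm-continuous. For large $k$, the group $\Gamma_k$ acts continuously on this space.

\begin{pro}\label{homotopy}
$\KK_\Gamma(A,B)$ is the inductive limit over $k$ of the sets $[\A_k,\ca{Z}(A,B)]_{\Gamma_k}$ of equivariant homotopy classes of equivariant maps.
\end{pro}

\begin{proof}
An equivariant map is a Kasparov module over $\A$ on $E_0$. By Theorem \ref{main}, it suffices to construct an inverse to this assignment on homotopy classes, at each level.

Let $(E,\pi,F)$ be a Kasparov module over $\A$ with $\|F\|\leq1$. The family $\int(g\cdot F)_\omega\,d\mu_\omega(g)$ is invariant and differs from $F$ by an element of $\fra{K}$. So we may assume that $g\cdot F=F$. By the stabilization theorem for compact groups \cite{Kas80}, there are $K_i$-equivariant even adjointable isometries $V_i:E\to E_0$. We choose them with ranges in mutually orthogonal $\Gamma_k$-invariant summands. In the notation of (\ref{cutoff}), put
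$$V_\omega=\sum_i\varrho_i(\omega)^{1/2}\,g_i(V_i),\qquad g_i\in\varpi_i(\omega).$$
This is an invariant family of isometries, and $(V\pi V^*,VFV^*)$ is an equivariant map to $\ca{Z}(A,B)$. The isometries $\cos\varsigma\oplus(\sin\varsigma)V:E\to E\oplus E_0$ show that it has the same class as $(E,\pi,F)$.

Any two invariant families of isometries $E\to E_0$ are homotopic. Indeed, we can first make their ranges orthogonal by shrinking $[0,1]$ onto its two halves, and then rotate one into the other. Applying the whole construction over $B[0,1]$ shows that it respects homotopies. So it is the required inverse.
\end{proof}

Let $X_k=\A_k/\G_{*,k}$ be the space of framed connections, with its residual $G$-action. We write $K^0_\G(\A)=\varinjlim K_G^0(X_k)$, using representable equivariant $K$-theory. For $M=S^1$, holonomy identifies $X_k$ with $G$ under conjugation. In that case, let $A_G$ be the algebra of continuous sections of the bundle $\A_k\times_{\G_{*,k}}A\to G$. It does not depend on $k$.

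\begin{thm}\label{computations}
$(1)$ $\KK_\G(\bb{C},\bb{C})\cong K_\G^0(\A)$ and $\KK_{\G_*}(\bb{C},\bb{C})\cong K^0(\Map_*(M,BG)_P)$, where the subscript denotes the component which classifies $P$.

$(2)$ If $KK_0(A,B)=KK_1(A,B)=0$, then $\KK_{\G_*}(A,B)=0$.

$(3)$ For $M=S^1$, we have $\KK_{LG}(A,B)\cong\ca{R}KK_G(G;A_G,B_G)$, with $\ca{R}KK$ in the sense of \cite{Kas88}.
\end{thm}

\begin{proof}
$(1)$ The action on $\ca{Z}(\bb{C},\bb{C})$ factors through $G$. So Proposition \ref{homotopy} gives the limits of $[X_k,\ca{Z}(\bb{C},\bb{C})]_G$ and of $[X_k,\ca{Z}(\bb{C},\bb{C})]$. The subspace where $\pi(1)=1$ is the standard space of odd Fredholm operators which represents $K_G^0$ \cite{ASe,FHT1}. Its inclusion is an equivariant homotopy equivalence. The usual inverse compresses $F$ to the range of $\pi(1)$, adds an invariant odd symmetry on $E_0^\infty$, and uses the shift isomorphism $\pi(1)E_0\oplus E_0^\infty\cong E_0^\infty\cong E_0$. Finally, $X_k$ is homotopy equivalent to $\Map_*(M,BG)_P$, compatibly in $k$ \cite[Proposition 2.4]{AB}, \cite[Section 5.1]{DK}.

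$(2)$ Equivariant maps $\A_k\to\ca{Z}(A,B)$ are sections of a fiber bundle over the Hilbert manifold $X_k$, which has the homotopy type of a CW complex. The fiber is weakly contractible, since $[S^n,\ca{Z}(A,B)]=KK(A,C(S^n)\otimes B)=0$ for all $n$. So all sections are homotopic.

$(3)$ An equivariant map $\A_k\to\ca{Z}(A,B)$ is the same thing as a cycle for $\ca{R}KK_G(G;A_G,B_G)$ on the standard Hilbert $B_G$-module, whose operator is a $G$-invariant self-adjoint contraction. By averaging over $G$ and the stabilization theorem, every cycle and every homotopy can be brought to this form.
\end{proof}

\begin{exs}
$(1)$ Let $M$ be an even-dimensional spin manifold, and let $D_\omega$ be the Dirac operator coupled to $W$ by a connection $\omega$. For one fixed $\omega_0$, the bounded transform of $D_{\omega_0}$ is a Fredholm representation of $\G$. The bounded transforms of the $D_\omega$ differ from it by a compact family. So $\Fam$ sends this representation to the Atiyah-Singer index class of the family $D_\omega$ \cite{ASi2}. Theorem \ref{computations} says that \emph{every} class in $K_\G^0(\A)$ is the family index of a Fredholm representation, which is unique up to homotopy.

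$(2)$ For $M=S^2$ and $G=SU(2)$, the space $\Map_*(M,BG)\simeq\Omega S^3$ has one cell in each even dimension. Hence $\KK_{\G_*}(\bb{C},\bb{C})\cong\prod_{n\geq0}\bb{Z}$. This group is uncountable, so it is much larger than the subgroup obtained from elliptic operators on $M$ by finite tensor constructions. For $M=S^4$ one obtains $K^0(\Omega_0^3G)$.

$(3)$ Let $M=S^1$, and let $G$ be simple and simply connected. Taking $A=\bb{C}$, and for $B$ the compact operators on a projective representation tensored with a Clifford algebra, Theorem \ref{computations} (3) identifies projective Fredholm representations of $LG$ with twisted equivariant $K$-theory of $G$. The members of the Dirac family of a positive energy representation \cite{FHT2} have compact resolvent, and they differ by bounded Clifford multiplications. So the class of that family is $\Fam$ of any one member. The Freed-Hopkins-Teleman construction is therefore inverted by the index map $\Ind$, in agreement with the expectation of \cite{T1}.
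\end{exs}

\end{document}
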